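\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Yt}{\widetilde{Y}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\mbox{\rule{1.2mm}{3mm}}\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}

\begin{document}

\title{Resolution of singularities of differential equations\\ up to bounded order}
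\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a resolution theorem for arbitrary tensor fields and differential operators on complex projective varieties. It holds in every dimension and assumes no integrability. On a suitable smooth birational model, such an object is locally a monomial times a logarithmic object whose order of vanishing is bounded in terms of the dimension and the type of the object alone.
\end{abstract}

\section{Introduction}

\subsection{Main result}

Let $X$ be an irreducible complex projective variety of dimension $n\geq1$. By an \emph{object} on $X$ we mean a rational section of a natural vector bundle. Tensor fields, linear differential operators and differential polynomials are examples. The \emph{type} of an object is the representation $W$ of the group of jets of coordinate changes which defines the bundle, so $\dim W$ is the rank of the bundle.

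Near a point of a simple normal crossing pair, take coordinates $(t_1,\dots,t_l,u_1,\dots,u_{n-l})$ in which the divisor is $t_1\cdots t_l=0$. The \emph{logarithmic components} of an object are its coefficients with respect to $t_i\del_{t_i}$, $\del_{u_j}$, $dt_i/t_i$ and $du_j$. Precise definitions are in Subsection \ref{ss:objects}.

\begin{thm}\label{thm:main}
Given finitely many non-zero objects on $X$, there exist a smooth projective variety $\Xt$, a birational morphism $\pi:\Xt\to X$ and a simple normal crossing divisor $D\subset\Xt$ with the following property. Let $\sigma$ be one of the objects, of type $W$. Around every point of $\Xt$ we have
\[
\sigma=t^q\cdot\sigma',\qquad q\in\Z^l,
\]
where the logarithmic components of $\sigma'$ are regular, and the restriction of at least one of them to $\{t_1=\dots=t_l=0\}$ vanishes at the point to order at most
\[
c_n(W)\leq (n-1)(\dim W-1).
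\]
Moreover, $\pi$ is an open immersion on $\Xt\setminus D$, and the objects have no zeros there.
\end{thm}

The constant $c_n(W)$ is defined in (\ref{eq:c}). It does not depend on $X$ or on the degrees of the coefficients. For a $1$-form, integrable or not, it equals $n(n-1)/2$. A linear differential operator of order $d$ takes everywhere on $\Xt$ the form
\[
t^q\sum_{|\mu|+|\nu|\leq d}p_{\mu\nu}(t,u)\,(t\del_t)^{\mu}\del_u^{\nu},
\qquad
\min_{\mu,\nu}\ \ord_u p_{\mu\nu}(0,u)\leq (n-1)\left(\binom{n+d}{d}-1\right).
\]

Let us recall the background. On a curve, every object is a power of the local parameter times a logarithmic object without zeros. This is where the theory of Newton polygons of ordinary differential equations starts. In higher dimension the leading part can vanish at special points of the divisor. Hironaka's theorem does not remove these zeros, because a blow up changes the logarithmic frame, and with it the ideal of the components.

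For flat connections, the corresponding bad points are the turning points. Sabbah \cite{sabbah} conjectured that blow ups remove them. T. Mochizuki \cite{mochi1} proved this for projective surfaces by reduction modulo $p$, and the general case is due to Kedlaya \cite{kedlaya} and Mochizuki \cite{mochi2}. For foliations there are the theorems of Seidenberg \cite{seidenberg} in dimension two, and of Cano \cite{cano}, Panazzolo \cite{panazzolo} and McQuillan--Panazzolo \cite{mp} in dimension three. In higher dimension, see \cite{abtw,bs} for special classes of foliations and \cite{cf} for local uniformization in codimension one. A reduction theorem for foliations of rank one is given in \cite[Appendix C]{entire}. A related problem for Poisson threefolds is treated in \cite{lmpz}.

All these results rely on integrability, which is automatic in rank one. We know of no earlier result in arbitrary dimension for non-integrable Pfaffian systems, for general tensor fields, or for partial differential operators of higher order.

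Kedlaya expresses the resolution of turning points by saying that the irregularity is a Cartier b-divisor. That is, its values on all the divisors over $X$ are computed by one divisor on one model. Theorem \ref{thm:main} gives a counterpart for every object. For a prime divisor $E$ over $X$, let $\ord_E(\sigma)$ be the least order along $E$ of the components of $\sigma$ in a frame which is logarithmic along $E$. Let $A(E)\geq0$ be the log discrepancy of $E$ with respect to $(\Xt,D)$.

\begin{thm}\label{thm:cartier}
In the situation of Theorem {\rm\ref{thm:main}}, let $\Delta$ be the divisor on $\Xt$ given locally by $t^q$. There is a constant $C$, depending only on $n$ and $W$, such that
\[
\bigl|\ord_E(\sigma)-\ord_E(\Delta)\bigr|\leq C\cdot A(E)
\]
for every prime divisor $E$ over $X$.
\end{thm}

For example, apply this to the classes of a linear differential operator modulo operators of order $<k$, for all $k$. Their orders along $E$ determine the Newton polygon of the operator along $E$. Thus finitely many divisors on one model determine all these orders, up to a uniform multiple of the log discrepancy. The error term is necessary: $\del/\del x$ has order $-1$ along every line $x=\mathrm{const}$ in the plane.

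Here is a consequence in birational geometry. Let $\cN$ be a distribution of rank $r$ on $X$, not necessarily integrable. On a simple normal crossing model $(X',D')$ it defines a saturated subsheaf of $T_{X'}(-\log D')$. Let $K_{\cN,X'}$ be the dual of the determinant of this subsheaf.

\begin{cor}\label{cor:adjoint}
There is a model $(\Xt,D)$ on which $K_{\Xt}+D+\epsilon K_{\cN,\Xt}$ is log canonical for every $\epsilon\geq0$ with $\epsilon(n-1)\bigl(\binom nr-1\bigr)\leq1$. This means the following. Let $f:X'\to\Xt$ be a birational morphism from a smooth projective variety, such that $D'=f^{-1}(D)\cup{\rm Exc}(f)$ is a simple normal crossing divisor. Then
\[
K_{X'}+D'+\epsilon K_{\cN,X'}-f^*\bigl(K_{\Xt}+D+\epsilon K_{\cN,\Xt}\bigr)
\]
is effective and exceptional.
\end{cor}

Theorem \ref{thm:main} stops short of normal forms, and we do not claim that $c_n(W)$ is optimal. The morphism $\pi$ is not canonical, and it may modify points where the objects are non-singular. Some positive bound is unavoidable, however. Euler's vector field $(x+y)\del_x+y^2\del_y$ has no logarithmically smooth model (see \cite[\S1.3]{abtw}). Hence no bound smaller than $b$ is possible for its $b$-th tensor power. Also, already for vector fields in dimension three, elementary singularities cannot always be reached by blow ups with smooth centres \cite[\S1.4]{panazzolo}.

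\subsection{Main ideas}

We use the induction of de Jong \cite{dejong}, Abramovich--de Jong \cite{adj} and Bogomolov--Pantev \cite{bp}. We present $X$ birationally as a finite cover of $B\times\mathbb{P}^1$, with coordinate $w$ on $\mathbb{P}^1$. We then mark finitely many sections $w=s$, and modify $B$.

For functions it is enough to mark the zeros and the poles. For other objects this leads to a circle. The leading components depend on the logarithmic frame of the final model of $B$, and that model depends on the marked sections.

We break the circle as follows. Whatever the frame of $B$ is, the components lie, up to powers of $w-s$, in one vector space $V$ of functions on the generic fibre. Its dimension $m$ is at most $\dim W$. Away from the zeros of the Wronskian of $V$, no non-zero element of $V$ vanishes to order $m$. So we mark the zeros of Wronskians, which are known in advance, and we lose at most $m-1$ at each step. This use of Wronskians is classical; see \cite{bm} for example.

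Two more points are needed. First, we must hand finitely many objects to the base before knowing its model. We show that finitely many bases of $V$ suffice for all valuations (Proposition \ref{prop:bases}). The proof combines a uniform Rolle lemma with P\'olya's derivation--division process \cite{polya}. Second, the sections are defined only over a Galois cover of $B$, and the model must descend. For this we also mark the roots of all the derivatives of a polynomial, as in Thom's lemma in real algebraic geometry (Lemma \ref{lem:fixed}).

\section{Preliminary}

\subsection{Toroidal varieties}

A \emph{toroidal variety} is a normal irreducible complex variety $Y$ with a reduced divisor $D=D_Y$ of the following local form. At each closed point $y$,
\begin{equation}\label{eq:chart}
\widehat{\cO}_{Y,y}\simeq\C[\![Q]\!][\![u_1,\dots,u_r]\!],
\end{equation}
where $Q$ is the monoid of lattice points of a strictly convex rational polyhedral cone, and $D$ corresponds to the toric boundary. The monomials are written $t^q$ for $q\in Q^{\rm gp}$. The sheaf $\Omega_Y^{\log}$ of logarithmic $1$-forms is locally free. It is formally generated by the $\dlog t^q$ and the $du_j$.

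A \emph{unit on $Y$} is a function which is regular and invertible on $Y\setminus D$. In (\ref{eq:chart}) it is a monomial times an invertible element, and its logarithmic differential is a section of $\Omega^{\log}_Y$. A fractional ideal is \emph{monomial} if it is formally generated by monomials at each point. An invertible fractional ideal is monomial if and only if it equals $\cO$ on $Y\setminus D$.

Let $f:Y'\to Y$ be a dominant morphism with $f(Y'\setminus D_{Y'})\subset Y\setminus D_Y$. It is \emph{log smooth} if $f^*\Omega^{\log}_Y\to\Omega^{\log}_{Y'}$ is a locally split injection. We write $\Omega^{\log}_{Y'/Y}$ for the cokernel, and $f$ is \emph{log \'etale} if this cokernel is zero. We use the following standard facts (\cite{kkms}, \cite{smochi}, \cite{niziol}).
\begin{description}
\item[(T1)] The normalization of $Y$ in a finite extension of $\C(Y)$ which is \'etale over $Y\setminus D$ is toroidal and log \'etale over $Y$.
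\item[(T2)] The normalized blow up of a monomial fractional ideal is toroidal and log \'etale over $Y$.
\item[(T3)] There is a projective birational log \'etale morphism $Y'\to Y$ such that $Y'$ is smooth and $D_{Y'}$ has simple normal crossings.
\end{description}

\begin{df}
A faithful action of a finite group $\Gamma$ on $(Y,D)$ is called Kummer if, for every closed point $y$, the stabilizer $\Gamma_y$ acts trivially on the fibre of $\Omega^{\log}_Y$ at $y$.
\end{df}

This property passes to subgroups. It also passes to a faithful action of $\Gamma'$ on $Y'$, if $Y'\to Y$ is log \'etale and equivariant for a homomorphism $\Gamma'\to\Gamma$. The next lemma is well known (compare \cite{adj}).

\begin{lem}\label{lem:quotient}
If $Y$ is projective and the action is Kummer, then $Y/\Gamma$ is toroidal and $Y\to Y/\Gamma$ is log \'etale.
\end{lem}
\pf
The residue maps the fibre of $\Omega^{\log}_Y$ at $y$ equivariantly onto $Q^{\rm gp}\otimes\C$. Hence $\Gamma_y$ acts trivially on $Q$, and $\gamma(t^q)=c_\gamma(q)t^q$ for a cocycle $c$ with values in $\Hom(Q^{\rm gp},\widehat{\cO}_{Y,y}^{\times})$. The group $1+\widehat{\mathfrak m}_y$ is uniquely divisible. So we may change the monomials in such a way that $c_\gamma(q)\in\C^\times$.

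The averages of the $u_j$ over $\Gamma_y$ have the same differentials at $y$ as the $u_j$, in the fibre of $\Omega^{\log}_Y$. So we may also assume that the $u_j$ are invariant. The ring of invariants is then $\C[\![Q\cap N]\!][\![u]\!]$, where $N=\bigcap_\gamma\ker c_\gamma$ has finite index in $Q^{\rm gp}$.
\qed

\subsection{Order of an ideal}

Let $I\subset\cO_Y(*D)$ be a non-zero coherent fractional ideal. Let $\cD I$ be generated by $I$ and by the images of its sections under logarithmic derivations. Locally $I$ lies in an invertible monomial ideal, and monomial ideals are stable under $\cD$. Hence the chain $I\subset\cD I\subset\cD^2I\subset\cdots$ becomes stationary.

Its limit $\cM(I)$ is monomial. Indeed, in (\ref{eq:chart}) the Euler derivations show that it is generated by elements $t^qf(u)$. The derivations $\del_{u_j}$ then show that it contains $t^q$ whenever $f\neq0$.

\begin{df}
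We say that $I$ has order $\leq c$ if $\cD^cI$ is invertible and monomial.
\end{df}

In that case $\cD^cI=\cM(I)$. This is the logarithmic order of \cite{atw}, taken after division by a monomial. If $Y'\to Y$ is log smooth, then
\begin{equation}\label{eq:pullback}
\cD(I\cO_{Y'})=(\cD I)\cO_{Y'} .
\end{equation}
So having order $\leq c$ is preserved by log smooth pull back.

The order can be read off from one valuation at each closed point $y$. Fix (\ref{eq:chart}) and an injective homomorphism $\lambda:Q^{\rm gp}\to\R$ which is positive on $Q\setminus\{0\}$. For $f=\sum_q t^qf_q(u)\neq0$, let $q_0$ minimize $\lambda(q)$ among the $q$ with $f_q\neq0$, and put
\[
v_y(f)=\bigl(\lambda(q_0),\ \ord_u f_{q_0}\bigr)\in\R\times\Z .
\]
With the lexicographic order, this defines a valuation of $\C(Y)$ centred at $y$. We write $v_y(I)$ for the least value on the stalk $I_y$.

\begin{lem}\label{lem:val}
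\mbox{}
\begin{enumerate}
\item If $f$ is a unit on $Y$, then the second component of $v_y(f)$ is $0$.
\item If $\delta$ is a logarithmic derivation at $y$, then $v_y(\delta f)\geq v_y(f)-(0,1)$ for all $f\in\C(Y)$.
\item Suppose that $\cM(I)$ is invertible. Then $\cD^cI=\cM(I)$ at $y$ if and only if the second component of $v_y(I)$ is at most $c$.
\end{enumerate}
\end{lem}
\pf
The first claim is clear. The second is clear for regular $f$, and it extends to quotients because $\delta f/f$ is additive in $f$.

For the third, write $I=\cM(I)\cdot I'$. Then $\cM(I')=\cO_Y$, so $I'$ is not contained in the ideal generated by the $t^q$ with $q\neq0$. Hence $v_y(I')=(0,e)$, where $e$ is the least order of $f_0(u)$ for $f\in I'_y$. This $e$ is also the second component of $v_y(I)$. By the second claim, $\cD^cI'$ is a proper ideal at $y$ if $c<e$. Differentiation in the $u_j$ shows that it is the unit ideal if $c\geq e$.
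\qed

\subsection{Objects}\label{ss:objects}

Fix $d\geq1$, large enough for all the objects considered. Let $G_n$ be the algebraic group of the automorphisms of $\C[\tau_1,\dots,\tau_n]/(\tau)^{d+1}$ which preserve $(\tau)$. Let $L$ be an algebraic extension of $\C(x_1,\dots,x_n)$. A \emph{coframe} is a basis $\alpha=(\alpha_1,\dots,\alpha_n)$ of $\Omega^1_{L/\C}$ consisting of closed forms. The dual derivations $\delta_1,\dots,\delta_n$ commute.

Let $\alpha'$ be another coframe, with dual derivations $\delta'_j$. On a small analytic open set we have $\alpha_i=da_i$ and $\alpha_i'=da'_i$ for coordinate systems $a$ and $a'$. The Taylor expansion of $a$ in $a'$ defines an element $g(\alpha',\alpha)\in G_n(L)$:
\begin{equation}\label{eq:g}
g(\alpha',\alpha):\ \tau_i\longmapsto\sum_{1\leq|\nu|\leq d}\delta'^{\nu}(a_i)\,\frac{\tau^\nu}{\nu!}.
\end{equation}
Its coefficients lie in $L$, because they are derivatives of the functions $\alpha_i(\delta'_j)$. The chain rule gives $g(\alpha'',\alpha)=g(\alpha'',\alpha')\circ g(\alpha',\alpha)$.

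\begin{df}
Let $W$ be a finite dimensional algebraic representation of $G_n$. An object $\sigma$ of type $W$ over $L$ is a family of vectors $\sigma_\alpha\in W\otimes_\C L$, indexed by the coframes, such that $\sigma_{\alpha'}=g(\alpha',\alpha)\sigma_\alpha$.
\end{df}

One of the vectors $\sigma_\alpha$ can be prescribed freely, and it determines the others. In particular, objects extend to algebraic extensions of $L$.

The trivial representation gives functions, and $(\tau)/(\tau)^2$ gives $1$-forms. The dual of $\C[\tau]/(\tau)^{d+1}$ gives differential operators $\sum p_\nu\delta^\nu$ of order $\leq d$. Duals, sums, tensor products and subquotients give all tensor fields, differential polynomials, and symbols of operators.

Let $Y$ be toroidal with function field $L$. A coframe is \emph{adapted} at $y$ if it is a basis of $\Omega_Y^{\log}$ near $y$. We consider objects only on those $Y$ which have an adapted coframe at every point. This holds for simple normal crossing pairs, and it is inherited by varieties log \'etale over $Y$.

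If $\alpha$ and $\alpha'$ are adapted at $y$, then $g(\alpha',\alpha)\in G_n(\cO_{Y,y})$ by (\ref{eq:g}). Hence the components of $\sigma_\alpha$ generate a well defined fractional ideal $I_Y(\sigma)$. If $Y'\to Y$ is log \'etale, then $I_{Y'}(\sigma)=I_Y(\sigma)\cO_{Y'}$. We say that $\sigma$ \emph{has order $\leq c$ on $Y$} if $I_Y(\sigma)$ lies in $\cO_Y(*D)$ and has order $\leq c$. A function has order $0$ if and only if it is a unit on $Y$.

For $z\neq0$, let $\rho(z)\in G_n$ multiply $\tau_n$ by $z$ and fix the other $\tau_i$. Write $W=\bigoplus_jW_j$, where $\rho(z)$ acts on $W_j$ by $z^j$. We regard $G_{n-1}$ as the subgroup of $G_n$ which transforms $\tau_1,\dots,\tau_{n-1}$ among themselves and fixes $\tau_n$. It commutes with $\rho$, so each $W_j$ is a representation of $G_{n-1}$. We put
\begin{equation}\label{eq:c}
c_1(W)=0,\qquad c_n(W)=\dim W-1+\max_{W_j\neq0}c_{n-1}(W_j)\quad(n\geq2).
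\end{equation}
Clearly $c_n(W)\leq(n-1)(\dim W-1)$.

\subsection{Families of pointed lines}

Let $B$ be a projective toroidal variety, and let $S\subset\C(B)$ be a finite set with at least two elements. We say that $S$ is \emph{prepared} on $B$ if the following conditions hold.
\begin{itemize}
\item The non-zero elements of $S$, and the differences of distinct elements of $S$, are units on $B$.
\item Every cross ratio $\chi$ of four distinct points of $S\cup\{\infty\}$ defines a morphism $B\to\mathbb{P}^1$.
\end{itemize}
Given the first condition, the second holds after the normalized blow up of the monomial ideal $\prod_\chi(1,\chi)$.

\begin{lem}\label{lem:lines}
Let $S$ be prepared on $B$. There is a projective toroidal variety $P$ with function field $\C(B)(w)$, log smooth over $B$, such that
\[
P\setminus D_P=\bigl\{(b,w)\in(B\setminus D_B)\times\C\ \big|\ w\neq s(b)\mbox{ for all }s\in S\bigr\}.
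\]
At every point of $P$, one of the forms $\eta_s=\dlog(w-s)$, $s\in S$, generates $\Omega^{\log}_{P/B}$. A group which acts on $(B,D_B)$ and permutes $S$ also acts on $(P,D_P)$, fixing $w$.
\end{lem}
\pf
The cross ratios embed the moduli space $\overline{M}_{0,S\cup\{\infty\}}$ of stable pointed rational curves in a product of projective lines \cite{ghp,knudsen}. So $S$ defines a morphism from $B$ to this space. Let $P$ be the pull back of the universal curve. Let $D_P$ be the union of the marked sections and the inverse image of $D_B$. The construction is equivariant.

\'Etale locally, $P$ is either $B\times\C$, with or without the zero section in the boundary, or the hypersurface $zz'=t$ in $B\times\C^2$, where $t$ is a monomial. Hence $P$ is toroidal and log smooth over $B$.

The sheaf $\Omega^{\log}_{P/B}$ is the relative dualizing sheaf twisted by the marked sections. On a stable rational curve it is generated by its global sections, and these are determined by their residues at the marked points. The form $\eta_s$ has residue $1$ at $s$, residue $-1$ at $\infty$, and residue $0$ at the other marked points. So the $\eta_s$ span the global sections on every fibre.
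\qed

If $\beta$ is an adapted coframe on $B$ and $\eta_s$ generates $\Omega^{\log}_{P/B}$, then $(\beta,\eta_s)$ is an adapted coframe on $P$.

Let $K$ be a finitely generated field over $\C$. All the extensions below are taken in an algebraic closure $\Fb$ of $F=K(w)$.

\begin{lem}\label{lem:units}
Let $L/F$ be a finite extension, and let $g_1,\dots,g_e\in L^\times$. There exist a monic polynomial $R\in K[w]$ with at least two distinct roots, and a finite set $U\subset K^\times$, with the following property. Let $B$ be a projective toroidal model of a finite extension $K'$ of $K$, on which the elements of $U$ are units. Let $S$ be prepared on $B$ and contain the roots of $R$. Then the normalization $Y$ of $P$ in $LK'$ is toroidal and log \'etale over $P$, and the $g_i$ are units on $Y$.
\end{lem}
\pf
Write $L=F(a)$. Consider the coefficients of the monic minimal polynomials of $a$, $g_i$ and $g_i^{-1}$ over $F$, together with the inverse of the discriminant of $a$. Choose $R$ so that each of these has the form $N/R^k$ with $N\in K[w]$. Let $U$ be the set of the non-zero coefficients of the numerators $N$.

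All these elements are then regular on $P\setminus D_P$. Hence $Y$ is \'etale over $P\setminus D_P$, and the $g_i^{\pm1}$ are regular over this open set. We conclude by (T1).
\qed

\begin{lem}\label{lem:fixed}
Let $K'/K$ be a finite Galois extension whose group $\Gamma$ has a Kummer action on a projective toroidal model $B$ of $K'$. Let $R\in K[w]$, and let $S$ be the set of the roots of all the non-constant derivatives $R^{(i)}$, $i\geq0$. Suppose that $S$ is prepared on $B$. Then the action of $\Gamma$ on $P$ is Kummer.
\end{lem}
\pf
Let $p\in P$ be a closed point. Let $S_p$ be the set of the $s\in S$ such that $\eta_s$ generates $\Omega^{\log}_{P/B}$ at $p$. It is non-empty and stable under $\Gamma_p$. For $s\in S_p$, the fibre of $\Omega_P^{\log}$ at $p$ is spanned by $\eta_s$ and the fibre of $\Omega^{\log}_B$. So it is enough to find an element of $S_p$ fixed by $\Gamma_p$.

Take a valuation $v$ of $K'(w)$ which dominates $\cO_{P,p}$. Take $s_0\in S_p$, and put $r=v(w-s_0)$. In $\Omega^{\log}_{P/B}$ we have $\eta_s=\frac{w-s_0}{w-s}\,\eta_{s_0}$. Hence $v(w-s)\leq r$ for all $s\in S$, with equality exactly when $s\in S_p$.

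Let $i$ be the largest index such that $R^{(i)}$ has a root in $S_p$. Let $e\geq1$ be the number of such roots, counted with multiplicity. Write $R^{(i)}(w+T)=\sum a_kT^k$. By the theory of Newton polygons, $e$ is the largest $k$ which minimizes $v(a_k)+kr$.

Non-zero integers have valuation $0$. So the same rule shows that $R^{(i+1)}$ has exactly $e-1$ roots $s$ with $v(w-s)\geq r$. These roots lie in $S$, hence in $S_p$. The maximality of $i$ gives $e=1$. Thus $R^{(i)}\in K[w]$ has a unique root in $S_p$, and $\Gamma_p$ fixes it.
\qed

\section{Wronskians and valuations}

We keep $K$, $F=K(w)$ and $\Fb$. Let $\Kb$ be the algebraic closure of $K$ in $\Fb$. It is the field of constants of $\del=\del/\del w$. In this section we fix $s\in\Kb$ and put
\[
z=w-s,\qquad\theta=z\del .
\]
A valuation means a valuation of $\Fb$, of any rank, which is trivial on $\C$.

\subsection{A uniform Rolle lemma}

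\begin{lem}\label{lem:rolle}
Let $h\in\Fb\setminus\Kb$. There is a finite set $\Sigma(h)\subset\Kb$ such that, for every valuation $v$, some $c\in\Sigma(h)$ satisfies
\[
v(h-c)\geq v(\theta h).
\]
\end{lem}
\pf
The field $\Fb$ is also an algebraic closure of $K(h)$. Apply Lemma \ref{lem:units}, with $h$ in place of $w$, to the field $K(h,z)$ and the element $z$. Let $\Sigma(h)$ be the set of the roots of the resulting polynomial.

By Hironaka's theorem and (T2), the field $K(\Sigma(h))$ has a projective toroidal model $B$ on which $\Sigma(h)$ is prepared and the elements of $U$ are units. We obtain a projective toroidal variety $Y$, log smooth over $B$, on which $z$ is a unit.

Let $y$ be the centre of $v$ on $Y$. By Lemma \ref{lem:lines}, there is $c\in\Sigma(h)$ such that $\dlog(h-c)$ generates $\Omega^{\log}_{Y/B}$ at $y$. In this sheaf we have
\[
\dlog z=\frac{h-c}{\theta h}\cdot\dlog(h-c).
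\]
The left side is a regular section. Hence $(h-c)/\theta h\in\cO_{Y,y}$.
\qed

\subsection{Finitely many bases}

Let $f_1,\dots,f_m\in\Fb$ be linearly independent over $\Kb$. We put
\[
\Phi_0=1,\qquad\Phi_j=\det\bigl(\theta^{k-1}f_i\bigr)_{1\leq i,k\leq j},\qquad\mu_i=\Phi_i/\Phi_{i-1}.
\]
The Wronskians $\Phi_j$ are non-zero. We call $g\in\Fb^\times$ \emph{moderate at $v$} if $v(\theta^kg)\geq v(g)$ for all $k\geq0$. By the Leibniz rule, the elements moderate at $v$ form a multiplicative group.

\begin{prop}\label{prop:bases}
There is a finite set $\cB$ of tuples $(e_1,\dots,e_m)$, with $e_i\in f_i+\sum_{l<i}\Kb f_l$, which has the following property. If $\Phi_1,\dots,\Phi_m$ are moderate at a valuation $v$, then some tuple in $\cB$ satisfies
\begin{equation}\label{eq:triang}
v(\theta^ke_i)\geq v(\mu_i)\qquad(1\leq i\leq m,\ k\geq0).
\end{equation}
For this tuple and all $a_1,\dots,a_m\in\Kb$, we have
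\begin{equation}\label{eq:orth}
\min_{0\leq k<m}v\Bigl(\theta^k\sum_ia_ie_i\Bigr)=\min_iv(a_i\mu_i).
\end{equation}
\end{prop}
\pf
We prove (\ref{eq:triang}) by induction on $m$. For $m=1$ take $e_1=f_1=\Phi_1$.

For $m>1$, put $f_i'=\theta(f_{i+1}/f_1)$ for $1\leq i<m$. These elements are linearly independent over $\Kb$, and their Wronskians satisfy
\[
\Phi_j'=\Phi_{j+1}/f_1^{j+1},\qquad\mu_i'=\mu_{i+1}/f_1 .
\]
Let $\cB'$ be the finite set given by induction. For $e'\in\cB'$, write $e_i'=f'_i+\sum_{l<i}c_{il}f'_l$. Then $e_i'=\theta h_i$, where
\[
h_i=\Bigl(f_{i+1}+\sum_{l<i}c_{il}f_{l+1}\Bigr)\Big/f_1\ \notin\Kb .
\]
Let $\cB$ consist of all the tuples
\[
e_1=f_1,\qquad e_{i+1}=f_1\cdot(h_i-c_i),\qquad\mbox{where }e'\in\cB'\mbox{ and }c_i\in\Sigma(h_i).
\]

Suppose that the $\Phi_j$ are moderate at $v$. Then so are the $\Phi'_j$. Hence some $e'\in\cB'$ satisfies $v(\theta^ke_i')\geq v(\mu_i')$ for all $i$ and $k$. By Lemma \ref{lem:rolle}, choose $c_i\in\Sigma(h_i)$ with $v(h_i-c_i)\geq v(e'_i)$. Then $v\bigl(\theta^k(h_i-c_i)\bigr)\geq v(\mu_i')$ for all $k\geq0$. Since $f_1$ is moderate at $v$, the Leibniz rule gives (\ref{eq:triang}).

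By (\ref{eq:triang}), the matrix $(\theta^{k-1}e_i/\mu_i)_{1\leq k,i\leq m}$ has its entries in the valuation ring of $v$. Its determinant is $\Phi_m/\prod\mu_i=1$. So it is invertible over the valuation ring. Applying it to the vector $(a_i\mu_i)$ gives (\ref{eq:orth}).
\qed

\section{Resolution}

\subsection{Galois models}

\begin{prop}\label{prop:galois}
Let $L$ be a finite extension of $F=\C(x_1,\dots,x_n)$, and let finitely many non-zero objects over $L$ be given. There exist a finite Galois extension $L'$ of $F$ containing $L$, and a projective toroidal model $Y$ of $L'$, with the following properties.
\begin{itemize}
\item $Y$ has an adapted coframe at every point.
\item $\Gal(L'/F)$ has a Kummer action on $Y$.
\item Each given object of type $W$ has order $\leq c_n(W)$ on $Y$.
\end{itemize}
\end{prop}
\pf
We may assume that $L/F$ is Galois. We use induction on $n$.

For $n=1$, let $Y$ be the smooth projective model of $L$. Let $D$ be a finite invariant set which contains the points with non-trivial stabilizer, the zeros and poles of $dx_1$, and those of the non-zero components of the objects in the coframe $dx_1$. All the assertions are then clear.

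Let $n\geq2$. Put $K=\C(x_1,\dots,x_{n-1})$, $w=x_n$ and $\beta^0=(dx_1,\dots,dx_{n-1})$.

\medskip\noindent
{\bf Step 1: the marked sections.}
Let $\sigma$ be one of the objects, of type $W$. Let $V\subset\Fb$ be the $\Kb$-vector space spanned by the components of $\sigma_{(\beta^0,dw)}$. Choose a basis $f_1,\dots,f_m$ of $V$ among these components. We have $m\leq\dim W$.

We apply Lemma \ref{lem:units} to $L$ and the following elements of $L^\times$, for all $\sigma$ at once:
\begin{itemize}
\item the non-zero components of $\sigma_{(\beta^0,dw)}$;
\item the Wronskians $\det(\del^{k-1}f_i)_{1\leq i,k\leq j}$ for $1\leq j\leq m$.
\end{itemize}
We obtain $R$ and $U$. Let $S\subset\Kb$ be the set of the roots of all the non-constant derivatives $R^{(i)}$, $i\geq0$. This set will not be changed again.

\medskip\noindent
{\bf Step 2: the objects on the base.}
Let $s\in S$ and $z=w-s$. The element $g\bigl((\beta^0,dz),(\beta^0,dw)\bigr)$ fixes $\tau_1,\dots,\tau_{n-1}$, and it adds to $\tau_n$ the non-constant part of the Taylor polynomial of $s$. So it lies in $G_n(\Kb)$. It follows that
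\[
\sigma_{(\beta^0,dz)}\in W\otimes_\C V .
\]
Let $\cB(\sigma,s)$ be the finite set of bases of $V$ which Proposition \ref{prop:bases} gives for $f_1,\dots,f_m$ and $\theta=z\del$. For each $e\in\cB(\sigma,s)$, write
\begin{equation}\label{eq:expand}
\sigma_{(\beta^0,dz)}=\sum_j\sum_{i=1}^me_i\cdot(\sigma^{ij})_{\beta^0},
\qquad(\sigma^{ij})_{\beta^0}\in W_j\otimes_\C\Kb .
\end{equation}
This defines objects $\sigma^{ij}$ of type $W_j$ over $\Kb$. As $\sigma$, $s$, $e$, $i$ and $j$ vary, there are finitely many of them. So they are defined over a finite extension of $K$.

\medskip\noindent
{\bf Step 3: the model.}
We apply the induction hypothesis to the following objects in dimension $n-1$:
\begin{itemize}
\item the non-zero $\sigma^{ij}$ of Step 2;
\item the elements of $U$, the non-zero elements of $S$, and the differences of distinct elements of $S$;
\item the functions $x_1,\dots,x_{n-1}$ and the form $dx_1\wedge\dots\wedge dx_{n-1}$.
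\end{itemize}
We obtain a Galois extension $K'$ of $K$ and a model $B$. The objects in the last two items have types of dimension one, so they have order $0$ on $B$. After the equivariant blow up of $\prod_\chi(1,\chi)$, which is log \'etale, we may assume that $S$ is prepared on $B$.

Let $P$ be given by Lemma \ref{lem:lines}, and let $Y_0$ be its normalization in $L'=LK'$. By Lemma \ref{lem:units}, $Y_0$ is toroidal and log \'etale over $P$, and the functions of Step 1 are units on $Y_0$. It has adapted coframes because $P$ does. By Lemma \ref{lem:fixed}, the action of $\Gal(L'/F)$ on $Y_0$ is Kummer.

The coframe $(\beta^0,dw)$ is adapted on $Y_0\setminus D_{Y_0}$. Hence $I_{Y_0}(\sigma)$ equals $\cO$ there, and the monomial ideal $\cM(I_{Y_0}(\sigma))$ is defined. Let $Y\to Y_0$ be the normalized blow up of the product of all the Galois conjugates of these ideals. It is log \'etale and equivariant, so $Y$ has the first two required properties. By (\ref{eq:pullback}), each $\cM(I_Y(\sigma))$ is invertible.

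\medskip\noindent
{\bf Step 4: the estimate.}
Fix $\sigma$ and a closed point $y\in Y$. By Lemma \ref{lem:val}(3), it remains to show that the second component of $v_y(I_Y(\sigma))$ is at most $c_n(W)$. Extend $v_y$ to a valuation $v$ of $\Fb$.

Choose $s\in S$ such that $\eta_s$ generates $\Omega^{\log}_{Y/B}$ at $y$, and put $z=w-s$. Let $\beta$ be an adapted coframe at the image of $y$ in $B$. Then $\alpha=(\beta,\dlog z)$ is adapted at $y$, and its last dual derivation is $\theta=z\del$. In particular, $\theta$ is a logarithmic derivation at $y$.

The function $z$ is a unit on $Y$. By Step 1, so are the Wronskians
\[
\Phi_j=z^{j(j-1)/2}\det(\del^{k-1}f_i)_{1\leq i,k\leq j},
\]
and hence the $\mu_i$. Therefore $\theta^k\Phi_j/\Phi_j\in\cO_{Y,y}$ for all $k$, and the $\Phi_j$ are moderate at $v$. Choose $e\in\cB(\sigma,s)$ which satisfies (\ref{eq:orth}) for $v$. Let $\sigma^{ij}$ be the corresponding objects.

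We now pass from $(\beta^0,dz)$ to $\alpha$. The transition from $(\beta^0,dz)$ to $(\beta,dz)$ is $g(\beta,\beta^0)\in G_{n-1}(K')$. The transition from $(\beta,dz)$ to $\alpha$ sends $\tau_n$ to $z(\exp\tau_n-1)$ and fixes the other $\tau_i$. It equals $g_0\circ\rho(z)$, where $g_0\in G_n(\C)$ sends $\tau_n$ to $\exp\tau_n-1$. So (\ref{eq:expand}) gives
\[
g_0^{-1}\sigma_\alpha=\sum_jz^j\sum_{i=1}^me_i\cdot(\sigma^{ij})_\beta .
\]
Since $g_0$ is constant, $I_Y(\sigma)$ is generated at $y$ by the functions $z^j\varphi$, where
\[
\varphi=\sum_{i=1}^m\ell\bigl((\sigma^{ij})_\beta\bigr)\,e_i\ \in L'
\]
and $\ell$ runs through a basis of the dual of $W_j$. By Lemma \ref{lem:val}(2),
\[
\min_{0\leq k<m}v(\theta^k\varphi)\ \leq\ v(\varphi)\ \leq\ \min_{0\leq k<m}v(\theta^k\varphi)+(0,m-1).
\]
We evaluate the minimum by (\ref{eq:orth}), and then take the minimum over $j$ and $\ell$. This gives
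\begin{equation}\label{eq:sandwich}
\kappa\ \leq\ v\bigl(I_Y(\sigma)\bigr)\ \leq\ \kappa+(0,m-1),
\qquad
\kappa=\min_{\sigma^{ij}\neq0}\Bigl(v(z^j\mu_i)+v\bigl(I_B(\sigma^{ij})\cO_Y\bigr)\Bigr).
\end{equation}

The second component of $v(z^j\mu_i)$ is $0$ by Lemma \ref{lem:val}(1). The morphism $Y\to B$ is log smooth, so $I_B(\sigma^{ij})\cO_Y$ has order $\leq c_{n-1}(W_j)$. By Lemma \ref{lem:val}(3), the second component of $\kappa$ is therefore at most $\max_jc_{n-1}(W_j)$.

The three terms of (\ref{eq:sandwich}) have the same first component. Hence the second component of $v(I_Y(\sigma))$ is at most
\[
m-1+\max_jc_{n-1}(W_j)\leq c_n(W).
\]
This completes the induction.
\qed

\subsection{Proof of Theorem \ref{thm:main}}

Choose a transcendence basis $x_1,\dots,x_n$ of $\C(X)$. Embed $X$ in a projective space, with homogeneous coordinates $X_0,\dots,X_N$ which do not vanish identically on $X$. Choose a homogeneous polynomial $\Psi$, non-zero on $X$, which vanishes on the singular locus of $X$ and wherever some $x_i$ is not regular. We add the following to the given objects:
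\begin{itemize}
\item the functions $X_k/X_0$, $\Psi/X_0^{\deg\Psi}$ and $x_i$;
\item the form $dx_1\wedge\dots\wedge dx_n$;
\item one non-zero component of each given object in the coframe $(dx_1,\dots,dx_n)$.
\end{itemize}
Apply Proposition \ref{prop:galois} with $L=\C(X)$, and put $H=\Gal(L'/\C(X))$.

The fractional ideal generated by the $X_k/X_0$ is monomial and $H$-invariant. After its normalized blow up, we may assume that $Y\to X$ is a morphism. The action of $H$ is still Kummer, and the bounds on the orders still hold.

By Lemma \ref{lem:quotient}, $Y/H$ is toroidal and $Y\to Y/H$ is log \'etale. Let $(\Xt,D)\to Y/H$ be a resolution as in (T3). Its composition with $Y/H\to X$ is a birational morphism $\pi$.

Let $\Yt$ be the normalization of $\Xt$ in $L'$. By (T1) it is toroidal and log \'etale over $\Xt$. It maps to $Y$, and this map is log \'etale because $\Yt$ and $Y$ are both log \'etale over $Y/H$. Let $\sigma$ be one of the objects, of type $W$, and put $c=c_n(W)$. We have $I_{\Xt}(\sigma)\cO_{\Yt}=I_Y(\sigma)\cO_{\Yt}$. Thus $I_{\Xt}(\sigma)\subset\cO_{\Xt}(*D)$, and by (\ref{eq:pullback})
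\[
\bigl(\cD^cI_{\Xt}(\sigma)\bigr)\cO_{\Yt}=\bigl(\cD^cI_Y(\sigma)\bigr)\cO_{\Yt}.
\]
The right side is invertible and monomial.

The finite morphism $\Yt\to\Xt$ is faithfully flat, since $\Yt$ is Cohen--Macaulay and $\Xt$ is smooth. Hence $\cD^cI_{\Xt}(\sigma)$ is invertible and equals $\cO$ outside $D$. Let $t^q$ be a local generator. Then $t^{-q}\sigma$ has regular logarithmic components. By the proof of Lemma \ref{lem:val}(3), one of them has order at most $c$ on $\{t_1=\dots=t_l=0\}$.

The added objects have order $0$, so they are regular and nowhere zero on $\Xt\setminus D$. Hence $(x_1,\dots,x_n)$ is \'etale on $\Xt\setminus D$, and the given objects have no zeros there. Moreover, $\pi$ maps $\Xt\setminus D$ into the open set where $X$ is smooth and the $x_i$ are regular. So $\pi$ is quasi-finite and birational on $\Xt\setminus D$. By Zariski's main theorem it is an open immersion there.
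\qed

\subsection{Proofs of Theorem \ref{thm:cartier} and Corollary \ref{cor:adjoint}}

Let $E$ be a prime divisor over $X$, with local ring $\cO_E$. Let $\alpha$ be an adapted coframe of $(\Xt,D)$ at the centre of $E$. Let $\alpha'$ be a coframe which is a basis of the forms logarithmic along $E$, at the generic point of $E$.

The forms $\alpha_i$ are logarithmic along $E$. So by (\ref{eq:g}), the coefficients of $g=g(\alpha',\alpha)$ lie in $\cO_E$. The determinant $J$ of the linear part of $g$ satisfies $\ord_E(J)=A(E)$, by the definition of the log discrepancy.

The coordinate ring of $G_n$ is generated by the coefficients of $g$ and by $J^{-1}$. Hence there is an integer $N_W$, depending only on $W$, such that $g$ and $g^{-1}$ act on $W$ by matrices with entries in $J^{-N_W}\cO_E$. Putting $I=I_{\Xt}(\sigma)$, we get
\begin{equation}\label{eq:frames}
\bigl|\ord_E(\sigma)-\ord_E(I)\bigr|\leq N_W\cdot A(E).
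\end{equation}

Each derivation dual to $\alpha$ is $J^{-1}$ times a derivation which is logarithmic along $E$. So it lowers $\ord_E$ by at most $A(E)$. With $c=c_n(W)$ we have $I\subset\cD^cI=\cO(-\Delta)$. Therefore
\begin{equation}\label{eq:ideal}
\ord_E(\Delta)\leq\ord_E(I)\leq\ord_E(\Delta)+c\cdot A(E).
\end{equation}
Theorem \ref{thm:cartier} follows from (\ref{eq:frames}) and (\ref{eq:ideal}), with $C=c+N_W$.

\medskip
For the corollary, let $\xi_1,\dots,\xi_r$ be rational vector fields which span $\cN$. Apply Theorem \ref{thm:main} to $\sigma=\xi_1\wedge\dots\wedge\xi_r$. Here $c\leq(n-1)\bigl(\binom nr-1\bigr)$.

Since $\sigma$ is a contravariant tensor, $g^{-1}$ acts on $W$ by a matrix with entries in $\cO_E$. Thus $\ord_E(\sigma)\leq\ord_E(I)$, and (\ref{eq:ideal}) gives
\[
\ord_E(\sigma)-\ord_E(\Delta)\leq c\cdot A(E).
\]
On any model, $K_{\cN}$ is represented by minus the divisor of $\sigma$ as a logarithmic polyvector field. On $\Xt$ that divisor is $\Delta$, because $\sigma'$ vanishes neither outside $D$ nor along a component of $D$. The difference in Corollary \ref{cor:adjoint} is therefore
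\[
\sum_{E\ {\rm exceptional}}\Bigl(A(E)-\epsilon\bigl(\ord_E(\sigma)-\ord_E(\Delta)\bigr)\Bigr)E .
\]
Its coefficients are at least $(1-\epsilon c)A(E)\geq0$.
\qed

\end{document}
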